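\documentclass[reqno]{amsart}
\usepackage[marginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{hypothesis}{Hypothesis}
\renewcommand\thehypothesis{(H\arabic{hypothesis})}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\allowdisplaybreaks

\title[H\'enon attractors under noise]{Small noise, even discrete, preserves the Lyapunov exponent and the SRB measure of H\'enon attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that H\'enon attractors at Wang--Young parameters keep a positive Lyapunov exponent under small additive noise, which need not have a density, and that their stationary measures and exponents converge to the SRB measure and its exponent as the noise vanishes.
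\end{abstract}
\maketitle

\section{Introduction}

A strange attractor is observed, in an experiment or on a computer, only through orbits that are perturbed at every step. One would like to know that its chaotic features survive these perturbations.

This problem has two parts. The first, known as stochastic stability, asks whether time averages along noisy orbits are close to those given by the Sinai--Ruelle--Bowen (SRB) measure. The second asks whether nearby orbits driven by the same noise still separate exponentially, and at nearly the same rate.

For uniformly hyperbolic attractors both parts are well understood, because invariant cones persist under perturbation \cite{Y86}. Without cones, the top Lyapunov exponent is in general only upper semicontinuous. A rare event can turn an expanded vector into the contracting direction and undo all its previous growth. Ledrappier and Young \cite{LY91} exclude this when the noise acts in a sufficiently regular way on tangent directions. Additive noise, however, changes the derivative only by moving the base point.

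The basic examples of attractors without invariant cones come from the H\'enon family
\begin{equation}\label{henon}
f(x,y)=f_{a,b}(x,y)=(1-ax^2+y,\;bx).
\end{equation}
Benedicks and Carleson \cite{BC} found strange attractors for a set of parameters of positive measure, and Benedicks and Young \cite{BY93} constructed their SRB measures. Wang and Young \cite{WY} extended these results and described the geometry of the critical set, where stable and unstable directions are tangent.

For noise with a density, stochastic stability was proved for quadratic maps in \cite{BY92,BaV,Shen}. Benedicks and Viana \cite{BV} proved it for H\'enon-like attractors, again for noise with a density, together with uniqueness of the stationary measure. Their theorem concerns measures, and convergence of measures gives no lower bound on exponents. Lower bounds under additive noise are known for maps that expand very strongly on most of the phase space \cite{LS,BXY1,BXY2}, but there the amplitude of the noise cannot tend to zero while the map is fixed. To our knowledge, it has remained open whether a H\'enon attractor has a positive exponent at all small noise levels, even for uniformly distributed noise.

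We answer this question for the Wang--Young parameters, and we need no density. Every tangent vector, at every point of the trapping region, almost surely grows at an exponential rate that is bounded below independently of the noise (Theorem \ref{thmA}). Moreover, all ergodic stationary measures are SRB, and they converge, together with their exponents, to the SRB measure of $f$ (Theorem \ref{thmB}). These results apply, for example, when a coin toss selects one of two H\'enon maps at each step. For such noise the stochastic stability appears to be new as well. Unlike \cite{BV}, we work with the family \eqref{henon} itself, and we do not discuss uniqueness of the stationary measure.

The proof has a deterministic half and a probabilistic half. In the first, we follow a vector along an arbitrary pseudo-orbit with errors of size $\eps$. We show that it recovers from every passage near the critical set, unless the distance is smaller than roughly $\sqrt\eps$. This uses the binding argument of \cite{BC}, the geometry of \cite{WY} and the hyperbolic times of \cite{Alves}. As in the one-dimensional results of \cite{Shen}, no slow recurrence of the critical orbits is needed. In the second half, we show that passages at distance $r$ have frequency at most a power of $r$, and that a given vector is unlikely to follow the contracting direction for long.

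The main technical difficulty is that discrete noise does not spread a point over a curve, so one cannot estimate probabilities by lengths. Instead, we trace each close passage back to the short time window in which the noise has just enough influence to prevent it, and we resample the noise in that window. A Wronskian identity shows that all the samples which still produce the passage satisfy one linear constraint. The probability of this constraint is then bounded by a Littlewood--Offord type argument.

Section \ref{sec2} contains the hypotheses and the statements. Section \ref{sec3} collects distortion estimates, which are used in Section \ref{sec4} to construct hyperbolic times along pseudo-orbits. Section \ref{sec5} contains the probability estimates. Theorem \ref{thmA} is proved in Section \ref{sec6} and Theorem \ref{thmB} in Section \ref{sec7}.

\section{Hypotheses and main results}\label{sec2}

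\subsection{Hypotheses}
Let $Q_a(x)=1-ax^2$ and let $e_1,e_2$ be the standard basis of $\mathbb R^2$. Fix an interval $[a_0,a_1]\subset[1.4,2)$ and a compact rectangle $R=I\times[-h,h]$ such that $I\supset[0,1]$ and
\[
Q_a(I)+[-h,h]\subset\operatorname{int}I\qquad\forall a\in[a_0,a_1].
\]
We consider $f=f_{a,b}$ with $a\in[a_0,a_1]$ and $b\ne0$ small. Then $f(R)\subset R$, and the distance from $f(R)$ to $\partial R$ is bounded below independently of $(a,b)$. Fix also constants $K\ge2$ and $c\in(0,1)$.

\begin{definition}
A \emph{critical pair} $(g,\zeta)$ consists of a $C^2$ function $g$ on an interval, with $|g|,|g'|,|g''|\le K|b|$, and a point $\zeta=(x_\zeta,g(x_\zeta))\in R$ such that, for $\tau=(1,g'(x_\zeta))$,
\begin{equation}\label{crit}
|Df^n(\zeta)\tau|\le(K|b|)^n,\qquad |Df^n(\zeta)e_2|\ge K^{-1}e^{cn}\qquad\forall n\ge1.
\end{equation}
\end{definition}

The first hypothesis says that, near the fold, the images of $R$ are thin strips around the graphs of critical pairs.

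\begin{hypothesis}\label{H1}
For every $k\ge1$ and every $z=(x,y)\in f^k(R)$ with $|x|\le1/K$, there are $j\in\{1,\dots,k\}$ and a critical pair $(g,\zeta)$, with $g$ defined at least on $[x-K^{-j},x+K^{-j}]$, such that
\begin{enumerate}
\item[(a)] the connected component of $z$ in $f^j(R)\cap\{(x',y'):|x'-x|\le K^{-j}\}$ is contained in $\{|y'-g(x')|\le K|b|^{j/4}\}$;
\item[(b)] either $j=k$ or $|x-x_\zeta|\ge K^{-j}$.
\end{enumerate}
\end{hypothesis}

An $f$-invariant probability is an \emph{SRB measure} if it has a positive exponent almost everywhere and absolutely continuous conditional measures on unstable manifolds. The next proposition restates results of Wang and Young in the form that we use.

\begin{proposition}\label{WYprop}
Let $a^*\in[1.5,2]$ be such that $Q_{a^*}$ is a Misiurewicz map. One can choose $[a_0,a_1]$ near $a^*$, and $R,K,c$, with the following property. For every small $b\neq0$ there is a set of $a\in[a_0,a_1]$ of positive Lebesgue measure for which $f_{a,b}$ satisfies \ref{H1} and has exactly one SRB measure in $R$.
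\end{proposition}

\begin{proof}
By \cite[Theorems 1.1, 1.3 and 1.8]{WY} (see also \cite[Section 2.1]{BS}), for a set of parameters of this kind there is a trapping region $R_0$, of height $O(|b|)$, which carries a unique SRB measure. Furthermore, there are nested sets $\mathcal C^{(i)}\subset R_i=f^i(R_0)$, starting from $\mathcal C^{(0)}=R_0\cap\{|x|<\delta\}$, with the following properties. The constants $\delta,\rho\in(0,1)$ and the implied constants do not depend on $(a,b)$.
\begin{itemize}
\item Each component $P$ of $\mathcal C^{(i)}$ is bounded by two vertical segments and two arcs of $\partial R_i$. These arcs have slope and curvature $O(|b|)$, length approximately $\min(2\delta,\rho^i)$, and Hausdorff distance $O(|b|^{i/2})$.
\item Each of the two arcs contains a point satisfying \eqref{crit}, within $O(|b|^{i/4})$ of its midpoint.
\item Each component of $P\cap R_{i+1}$ is the region between two arcs of $\partial R_{i+1}$, of slope and curvature $O(|b|)$, that stretch across $P$. It contains exactly one component of $\mathcal C^{(i+1)}$.
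\end{itemize}
Choose $R$ with $f(R)\subset\operatorname{int}R_0$, and take $K$ large. Given $z$ and $k$ as in \ref{H1}, let $j\le k$ be the largest integer such that $z$ lies in the horizontal middle half of a component $P$ of $\mathcal C^{(j-1)}$. Since $f^j(R)$ does not meet $\partial R_{j-1}$, the component in (a) stays inside $P$. If $j=k$, take the upper side of $P$ as the graph of $g$. If $j<k$, then $z$ lies in a component of $P\cap R_j$, and we take the upper side of that component. In this case $z$ is outside the middle half of the corresponding component of $\mathcal C^{(j)}$, which gives (b).
\end{proof}

The second hypothesis concerns the law $\nu$ of the noise.

\begin{hypothesis}\label{H2}
The Borel probability $\nu$ is supported in the closed unit disc of $\mathbb R^2$, and no non-horizontal line has full $\nu$-measure.
\end{hypothesis}

This allows every law on the disc that has a density, and every law on its horizontal diameter other than a point mass. In the coordinates $(X,Y)=(ax,ay)$, horizontal noise amounts to choosing the parameter $a$ at random in the family $(X,Y)\mapsto(a-X^2+Y,bX)$.

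Let $\omega=(\xi_1,\xi_2,\dots)$ be an independent sequence with law $\nu$. For $\eps>0$ small and $z_0=z\in R$, we set
\[
z_{n+1}=f(z_n)+\eps\xi_{n+1},\qquad f^n_\omega(z)=z_n .
\]
This defines a Markov chain on $R$.

\subsection{Positive Lyapunov exponents}

\begin{theorem}\label{thmA}
There are $b_0,\chi_0>0$, depending only on $[a_0,a_1],R,K,c$, with the following property. Suppose that $0<|b|<b_0$ and that \ref{H1} and \ref{H2} hold. Then, for every sufficiently small $\eps>0$, every $z\in R$ and every unit vector $V$,
\begin{equation}\label{EoA}
\EE\log|Df^n_\omega(z)V|\ge\chi_0n\qquad\text{for } n=\lceil(\log\eps)^2\rceil,
\end{equation}
and
\begin{equation}\label{as}
\liminf_{n\to\infty}\frac1n\log|Df^n_\omega(z)V|\ge\chi_0\qquad\text{almost surely.}
\end{equation}
\end{theorem}

Property \eqref{EoA} is known as uniform expansion on average. It is a standard assumption in the study of random area-preserving maps \cite{Chung,DFO}.

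\subsection{The zero-noise limit}
For a probability $\mu$ on $R$ that is stationary at noise level $\eps\ge0$, define
\[
\lambda_T(\mu)=\frac1T\int\EE\log\|Df^T_\omega(z)\|\,d\mu(z),\qquad
\lambda(\mu)=\inf_{T\ge1}\lambda_T(\mu)=\lim_{T\to\infty}\lambda_T(\mu).
\]
Let $h(\mu)$ be the entropy of the random composition relative to the noise. For $\eps=0$ these are the usual integrated top exponent and entropy of $f$.

An ergodic stationary measure with $\lambda(\mu)>0$ is called SRB if its sample measures have absolutely continuous conditional measures on unstable manifolds. The second exponent is $\log|b|-\lambda(\mu)<0$, so this is equivalent to $h(\mu)=\lambda(\mu)$ by \cite[Theorem VI.1.1]{LQ}.

\begin{theorem}\label{thmB}
Under the assumptions of Theorem \ref{thmA}, the following hold.
\begin{enumerate}
\item[(i)] For small $\eps>0$, every ergodic stationary measure $\mu$ on $R$ is SRB, and $h(\mu)=\lambda(\mu)\ge\chi_0$.
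\item[(ii)] Let $\mu_j$ be ergodic stationary measures at noise levels $\eps_j\downarrow0$, with $\mu_j\to\mu$ weakly. Then $\mu$ is an SRB measure of $f$, and $\lambda(\mu_j)\to\lambda(\mu)$.
\item[(iii)] Suppose that $f$ has only one SRB measure $\mu_0$ in $R$, as in Proposition \ref{WYprop}. Let $\varphi\in C^0(R)$ and $\delta>0$. If $\eps>0$ is small enough, then for every $z\in R$ and every unit vector $V$, almost surely,
\[
\limsup_{n\to\infty}\left(\Big|\frac1n\sum_{i<n}\varphi(z_i)-\int\varphi\,d\mu_0\Big|+\Big|\frac1n\log|Df^n_\omega(z)V|-\lambda(\mu_0)\Big|\right)\le\delta .
\]
\end{enumerate}
\end{theorem}

\section{Distortion estimates}\label{sec3}

In this section we compare derivatives along a pseudo-orbit with derivatives along a critical orbit. We begin with a reduction and some conventions.

The first inequality in \eqref{crit}, for $n=1$, gives $|x_\zeta|\le K|b|$. Hypothesis \ref{H1} provides at least one critical pair. Hence parameters satisfying \ref{H1} can accumulate at $(\bar a,0)$ only if
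\[
|(Q_{\bar a}^{n-1})'(1)|\ge K^{-1}e^{cn}\qquad\forall n\ge1 .
\]
These Collet--Eckmann parameters $\bar a$ form a compact set. It is therefore enough to fix one of them and to prove the theorems for $(a,b)$ close to $(\bar a,0)$.

The letter $C$ denotes large constants that depend only on $R,K,c,\bar a$. We take $(a,b)$ close to $(\bar a,0)$ after these constants are chosen. The letter $D$ denotes large constants that may also depend on $b$ and $\nu$. The level $\eps$ is taken small last. We write
\[
L=\log(1/\eps),\qquad \Lambda=\log(5/|b|).
\]

\subsection{Linear estimates}
An \emph{$\eps$-orbit} is a sequence $z_n=(x_n,y_n)\in R$, $n\ge0$, with $|z_{n+1}-f(z_n)|\le\eps$. We put $A_n=Df(z_n)$ and $A_{i,n}=A_{n-1}\cdots A_i$. A \emph{tangent orbit} is a non-zero solution of $v_{n+1}=A_nv_n$. The first coordinate of $v_n$ is denoted by $u_n$.

Since $I$ is bounded and $Q_a$-invariant, $|2ax|\le4$ on $I$. Thus
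\[
\|A_n\|\le5,\qquad\|A_n^{-1}\|\le e^\Lambda,\qquad\det A_n=-b,\qquad A_ne_2=e_1 .
\]
Two $\eps$-orbits satisfy $|z_n'-z_n|\le5^n(|z_0'-z_0|+\eps)$. We also have
\[
Df(z')-Df(z)=-2a(x'-x)e_1e_1^{T},\qquad f(z')-f(z)-Df(z)(z'-z)=-a(x'-x)^2e_1 .
\]

Let $v,v'$ be tangent orbits over two $\eps$-orbits. The first of these formulas gives
\[
\det(v_{l+1},v'_{l+1})=-b\big(\det(v_l,v'_l)-2a(x_l'-x_l)u_lu_l'\big).
\]
Summing, we obtain the Wronskian identity
\begin{equation}\label{wronsk}
2a\sum_{l=i}^{n-1}(-b)^{-l}(x'_l-x_l)u_lu'_l=(-b)^{-i}\det(v_i,v_i')-(-b)^{-n}\det(v_n,v_n').
\end{equation}

Now let $v,V$ be tangent orbits over the same $\eps$-orbit, and write $V_l=\gamma_lv_l+V_l^\perp$ with $V_l^\perp\perp v_l$. For $l\ge i$,
\begin{equation}\label{split}
|V_l^\perp|=\frac{|\det(v_l,V_l)|}{|v_l|}\le|b|^{l-i}\frac{|v_i||V_i|}{|v_l|},\qquad|\gamma_{l+1}-\gamma_l|\le\frac{5|V_l^\perp|}{|v_{l+1}|}.
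\end{equation}
Consequently,
\begin{equation}\label{triang}
\|A_{i,n}\|\le\frac{|v_n|}{|v_i|}+|b|^{n-i}\frac{|v_i|}{|v_n|}+5\sum_{l=i}^{n-1}|b|^{l-i}\frac{|v_i||v_n|}{|v_l||v_{l+1}|}.
\end{equation}

\begin{lemma}\label{onevector}
Let $0<\vartheta\le1$ and $|b|\le\frac12 5^{-2/\vartheta}$. There is $C_\vartheta$, depending only on $\vartheta$, such that every tangent orbit satisfies
\[
\|A_{i,n}\|\le C_\vartheta\,\frac{|v_n|\,|v_i|^\vartheta}{\min_{i\le l\le n}|v_l|^{1+\vartheta}}\qquad\forall i\le n.
\]
\end{lemma}

\begin{proof}
Put $\beta=5^{-1/\vartheta}$ and let $j\in[i,n]$ minimize $\beta^{-j}|v_j|$. Then $|v_l|\ge\beta^{l-j}|v_j|$ for $j\le l\le n$, so \eqref{triang} gives $\|A_{j,n}\|\le(2+10/\beta)|v_n|/|v_j|$. Also $|v_j|\le\beta^{j-i}|v_i|$, so $\|A_{i,j}\|\le5^{j-i}\le(|v_i|/|v_j|)^\vartheta$.
\end{proof}

\begin{lemma}\label{perturb}
Suppose that $\|A_{i,n}\|\le\beta_iW_n$ for $0\le i\le n\le p$, and put $S=\sum_{n<p}\beta_{n+1}W_n^2$.
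\begin{enumerate}
\item[(a)] Let $X_n$ be vectors with $|X_{n+1}-A_nX_n|\le\delta+4|X_n|^2$. Suppose that $\sigma\ge\beta_0|X_0|+\delta\sum_{i=1}^p\beta_i$ and $16\sigma S\le1$. Then $|X_n|\le2\sigma W_n$ for $n\le p$. If $\delta=0$, then also $|X_n-A_{0,n}X_0|\le16\sigma^2SW_n$.
\item[(b)] Let $A_n'$ be matrices with $\varkappa:=\sum_{n<p}\beta_{n+1}\|A_n'-A_n\|W_n\le\frac12$. Then $\|A'_{i,n}-A_{i,n}\|\le2\varkappa\beta_iW_n$ for $i\le n\le p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both statements follow by induction on $n$ from the formulas
\[
X_n=A_{0,n}X_0+\sum_{l<n}A_{l+1,n}(X_{l+1}-A_lX_l),\qquad
A'_{i,n}-A_{i,n}=\sum_{l=i}^{n-1}A_{l+1,n}(A'_l-A_l)A'_{i,l},
\]
on inserting $|X_l|\le2\sigma W_l$ and $\|A'_{i,l}\|\le2\beta_iW_l$ for $l<n$.
\end{proof}

\subsection{Pseudo-orbits near a critical point}
Put $c_1=c/2$ and define $\eta_0>0$ by $5^{4\eta_0}=e^{c_1/2}$. The next proposition is a version of the binding argument of \cite{BC}.

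\begin{proposition}\label{binding}
There are $C_1\ge2$ and $d_1>0$, depending only on $K,c$, with the following property. Let $(g,\zeta)$ be a critical pair, let $0<r\le d_1$, and let $(z_n)$ be an $r^2$-orbit with $x_0$ in the domain of $g$. Let $v_n=A_{0,n}(1,\varsigma)$ and $w_n=A_{0,n}e_2$. Suppose that
\begin{equation}\label{position}
|x_0-x_\zeta|\le r,\qquad|y_0-g(x_0)|+|\varsigma-g'(x_0)|\le r^2 .
\end{equation}
Then there is an integer $p$, with $1\le p\le C_1\log(1/r)$, such that
\begin{enumerate}
\item[(a)] $|v_n|\le C_1^{n+1}(|b|^n+r)$ for all $n\ge0$;
\item[(b)] $C_1^{-1}e^{c_1n}\le|w_n|\le11r^{-1-\eta_0}$ for $n\le p$, and $|w_p|\ge r^{-1-\eta_0}$;
\item[(c)] if $|x_0-x_\zeta|=r$, then $|v_n|\ge C_1^{-1}re^{c_1n}$ for $n\le p$, and $|v_p|\ge r^{-\eta_0}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\zeta_n=f^n(\zeta)$, $B_n=Df(\zeta_n)$, $\tau_n=B_{0,n}\tau$ and $W_n=\max_{j\le n}|B_{0,j}e_2|\le5^n$. By \eqref{crit} and Lemma \ref{onevector} with $\vartheta=c_1/\log5$,
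\[
\|B_{i,n}\|\le\beta_iW_n,\qquad\text{where }\beta_i=Ce^{-c_1i}.
\]
Let $p$ be the first time at which $W_p\ge2r^{-1-\eta_0}$. Then $p\le C\log(1/r)$ and $W_p=|B_{0,p}e_2|\le10r^{-1-\eta_0}$. Since $W_n^{4\eta_0}\le e^{c_1n/2}$, the sum $S$ of Lemma \ref{perturb} satisfies
\[
r^2S\le Cr^2W_p^{2-4\eta_0}\le Cr^{2\eta_0}.
\]

Put $d=x_0-x_\zeta$ and $X_n=z_n-\zeta_n-d\tau_n$. Then $|X_0|\le2r^2$ and $|X_{n+1}-B_nX_n|\le Cr^2+4|X_n|^2$. If $d_1$ is small, Lemma \ref{perturb}(a) gives
\[
|z_n-\zeta_n|\le2r(K|b|)^n+Cr^2W_n\qquad\forall n\le p.
\]
So Lemma \ref{perturb}(b) applies with $\varkappa\le Cr+Cr^2S\le Cr^{2\eta_0}$. For $d_1$ small we obtain
\begin{equation}\label{compare}
\|A_{i,n}\|\le2\beta_iW_n,\qquad|w_n-B_{0,n}e_2|\le W_n/10\qquad\forall i\le n\le p.
\end{equation}
In particular, $0.9W_p\le|w_p|\le2\beta_nW_p|w_n|$. This proves (b).

Next, we have
\[
v_n=\tau_n+A_{0,n}(v_0-\tau)+\sum_{i<n}A_{i+1,n}(A_i-B_i)\tau_i .
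\]
Here $|v_0-\tau|\le r^2+K|b|r$ and $|(A_i-B_i)\tau_i|\le Cr(5K|b|)^i$ for all $i$, which proves (a).

Finally, let $|d|=r$ and take $n=p$ in the last display. The term $i=0$ equals $-2adw_p$ and has norm at least $2rW_p$. By \eqref{compare}, the other terms add up to at most $2+C(r+|b|)rW_p\le rW_p$. Hence $rW_p\le|v_p|\le2\beta_nW_p|v_n|$ for every $n\le p$, which proves (c).
\end{proof}

\section{Existence of hyperbolic times}\label{sec4}

This section is deterministic, and its results hold along every $\eps$-orbit. We first describe what can happen between consecutive hyperbolic times (Proposition \ref{gap}). We then show that an expanded vector always appears within logarithmic time (Proposition \ref{start}).

\subsection{Hyperbolic times and critical times}
Away from the fold we rely on the Collet--Eckmann map $Q=Q_{\bar a}$. By a theorem of Nowicki \cite{Now}, there is $\lambda_0>1$ such that
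\begin{equation}\label{nowicki}
|(Q^n)'(x)|\ge C^{-1}\lambda_0^n\min_{0\le j<n}|Q'(Q^j(x))|\qquad\forall x\in I,\ n\ge1.
\end{equation}

\begin{lemma}\label{onedim}
There are $\kappa\in(0,1)$ and $N_1\ge1$ such that, for every $d_0>0$, there is $N>N_1$ for which the following holds when $(a,b,\eps)$ is close to $(\bar a,0,0)$. Let $m\ge1$ and let $v$ be a tangent orbit with $|v_m\cdot e_2|\le|b||v_m|$. Then either $|v_n|\ge2|v_m|$ for some $n\in(m,m+N]$, or there is $t\in[m,m+N_1]$ with $|x_t|\le d_0/2$ and $|u_t|\ge\kappa|v_m|$.
\end{lemma}

\begin{proof}
Suppose that $x\in I$ and $|(Q^n)'(x)|\le3$ for all $n$. By \eqref{nowicki}, $\inf_n|Q^n(x)|=0$. Whenever $|Q^n(x)|<|Q^j(x)|$ for all $j<n$, inequality \eqref{nowicki} at time $n+1$ gives $|(Q^n)'(x)|\ge C^{-1}\lambda_0^n$. By continuity this also holds if $Q^n(x)=0$. Such times $n$ are therefore bounded by a constant $N_1$. Hence there is $n\le N_1$ with $Q^n(x)=0$ and $|(Q^n)'(x)|\ge C^{-1}=:2\kappa$.

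Every other $x\in I$ satisfies $|(Q^n)'(x)|>3$ for some $n$. Since $|y_m|\le C|b|+\eps$, the lemma follows by continuity and compactness of $I$.
\end{proof}

We can now fix the remaining constants. Choose $d_0\le\min\{d_1,1/K,1/e\}$ with $d_0^{\eta_0/2}\le\kappa$, and let $N$ be given by Lemma \ref{onedim}. Put
\begin{equation}\label{constants}
\chi=\min\Big\{\frac{\log2}N,\frac{c_1}4,\frac{\eta_0}{2(N_1+C_1)}\Big\},\quad C_2=2\cdot5^{N_1}C_1^2,\quad\eta=\frac\chi{6\log C_2},\quad\theta=\frac\eta{10}.
\end{equation}
None of these depends on $b$, and $\eta\le\eta_0/2$. Finally, define $r_*$ by
\[
r_*^{2+\theta}=\eps .
\]

\begin{definition}\label{defhyp}
For a tangent orbit $(v_n)_{n\ge s}$, set
\[
W_n=\max_{s\le j\le n}e^{\chi(n-j)}|v_j|,\qquad U_n=\frac1{W_n}\sum_{l=s}^n\frac{W_l^{2+\theta}}{|v_l|^{1+\theta}} .
\]
A time $m\ge s$ is \emph{hyperbolic} if $W_m=|v_m|$. A hyperbolic time $m$ is \emph{$r$-critical} if there is $t\in[m,m+N_1]$ such that
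\begin{equation}\label{rcrit}
|u_t|\ge\kappa|v_m|,\qquad|v_{t+j}|\le C_1^{j+1}(|b|^j+r)|u_t|\quad\forall j\ge0 .
\end{equation}
The \emph{run} from a time $s\ge2$ is the tangent orbit $v_n=A_{s,n}e_1$, $n\ge s$.
\end{definition}

Roughly speaking, $1/U_m$ is the size that a perturbation can reach at time $m$ while still evolving linearly.

\subsection{Gaps between hyperbolic times}

\begin{proposition}\label{gap}
Let $m$ be a hyperbolic time of a run $v$, and put $r_m=\max\{r_*,d_0|v_m|^{-2}\}$. Then at least one of the following holds.
\begin{enumerate}
\item[(i)] \emph{Recovery.} There are a next hyperbolic time $m'$ and a number $\rho=\rho(m)\in[r_m,1]$ such that
\[
C_2^{-(m'-m)}\le\rho,\qquad m'-m\le C\log(e/\rho),
\]
and
\begin{equation}\label{ingap}
|v_l|\ge C^{-1}\rho\,e^{c_1(l-m)}|v_m|\qquad\forall l\in[m,m'].
\end{equation}
If $\rho<1$, then $m$ is $\rho$-critical.
\item[(ii)] \emph{Breakdown.} The time $m$ is $r_m$-critical. For some $s'\in(m,m+N_1+1]$, the run $w$ from $s'$ has a hyperbolic time $m''\le s'+C_1\log(1/r_m)$ with
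\[
|w_{m''}|\ge r_m^{-1-\eta},\qquad U_{m''}\le Cr_*^{-1+2\eta},\qquad|w_l|\ge C_1^{-1}\quad\forall l\in[s',m''].
\]
\end{enumerate}
\end{proposition}

\begin{proof}
If the next hyperbolic time is at most $m+N$, then (i) holds with $\rho=1$, because $|v_l|\ge5^{-N}|v_{m'}|$. Assume that this is not so. Since $e^{\chi N}\le2$, Lemma \ref{onedim} gives $t\in[m,m+N_1]$ with $|x_t|\le d_0/2$ and $|u_t|\ge\kappa|v_m|$. Let $s$ be the starting time of the run, and extend the run by $v_{s-1}=e_2$. The vectors $\hat v_n=v_n/u_t$ satisfy $|\hat v_n|\le C$ for $s-1\le n\le t$. Write $\hat v_t=(1,\varsigma)$.

\emph{Step 1: finding a critical pair.} As in \cite{WY}, we use the fact that a curve confined to a thin strip is almost parallel to it. Let
\[
k=\min\{t-s+1,\,k_0\},\qquad k_0=\lceil10L/\log(1/|b|)\rceil .
\]
For any given $C$ we have $C^k\eps\le r_*^2/2$, provided that $b$ and then $\eps$ are small. The true orbit $\bar z_n=f^{n-t+k}(z_{t-k})$ satisfies $|\bar z_n-z_n|\le5^k\eps\le K^{-k}/2$ for $t-k\le n\le t$. Apply \ref{H1} to $\bar z_t\in f^k(R)$ to obtain $j\le k$ and $(g,\zeta)$.

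Consider the curve
\[
\Gamma(\sigma)=(\Gamma_1(\sigma),\Gamma_2(\sigma))=f^j(\bar z_{t-j}+\sigma\hat v_{t-j}),\qquad|\sigma|\le|b|^{j/8}.
\]
Since $t-k\ge1$, the point $\bar z_{t-j}$ is at a definite distance from $\partial R$. So $\Gamma$ lies in $f^j(R)$. Its length is less than $K^{-j}$, and hence it lies in the component described in \ref{H1}(a). The function $\psi=\Gamma_2-g\circ\Gamma_1$ therefore satisfies $|\psi|\le K|b|^{j/4}$ and $|\psi''|\le C^j$. Taylor's formula gives $|\psi'(0)|\le C^j|b|^{j/8}$. As $|\Gamma(0)-z_t|+|\Gamma'(0)-\hat v_t|\le C^k\eps$, we obtain
\[
|y_t-g(x_t)|+|\varsigma-g'(x_t)|\le C^j|b|^{j/8}+C^k\eps\le|b|^{j/10}+r_*^2/2 .
\]

Put $r=\max\{r_m,|x_t-x_\zeta|\}\le d_0$. There are three cases:
\begin{itemize}
\item if $j<k$, then $r\ge K^{-j}/2$ by \ref{H1}(b);
\item if $j=t-s+1$, then $r\ge d_0|v_m|^{-2}\ge d_05^{-2j}$;
\item if $j=k_0$, then $|b|^{j/10}\le\eps\le r_*^2/2$.
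\end{itemize}
In each case $|b|^{j/10}\le r^2/2$. So \eqref{position} holds at time $t$, and Proposition \ref{binding} applies from that time on. Let $p$ be the integer it provides. By part (a), $m$ is $r$-critical.

\emph{Step 2: the case $r>r_m$.} Here $r=|x_t-x_\zeta|$, and we prove (i) with $\rho=r$. By Proposition \ref{binding}(c) and \eqref{constants},
\[
|v_{t+p}|\ge\kappa r^{-\eta_0}|v_m|\ge r^{-\eta_0/2}|v_m|\ge e^{\chi(t+p-m)}|v_m| .
\]
So $m'$ exists and $m'\le t+p\le m+C\log(1/r)$. Part (c) also gives \eqref{ingap} for $l\ge t$. For $m\le l\le t$ we use $|v_l|\ge5^{-N_1}|v_t|$.

Let $n=m'-t$, which is positive because $N>N_1$. By \eqref{rcrit},
\[
1\le|v_{m'}|/|v_m|\le5^{N_1}C_1^{n+1}(|b|^n+r)\le\tfrac12+5^{N_1}C_1^{n+1}r .
\]
Hence $r\ge C_2^{-(m'-m)}$.

\emph{Step 3: the case $r=r_m$.} We prove (ii) with $s'=t+1$, so that $w_n=A_{t,n}e_2$. In this step $W$ and $U$ refer to $w$. Let $m''$ be an index realizing the maximum that defines $W_{t+p}$. It is a hyperbolic time, and Proposition \ref{binding}(b) gives
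\[
11r^{-1-\eta_0}\ge|w_{m''}|\ge e^{-\chi p}r^{-1-\eta_0}\ge r^{-1-\eta_0/2}.
\]
For $s'\le l\le m''$ we have $W_l\le5^{l-s'}$, and so
\[
|w_l|\ge C_1^{-1}e^{c_1(l-s')}\ge C_1^{-1}e^{c_1(l-s')/2}W_l^{4\eta_0}.
\]
Since $\theta\le\eta_0$, it follows that $U_{m''}\le CW_{m''}^{1-3\eta_0}\le Cr^{-1+2\eta_0}\le Cr_*^{-1+2\eta}$.
\end{proof}

In case (i) we call $[m,m')$ a \emph{gap} of \emph{depth} $\rho(m)$. Suppose that $m_0\le m$ are hyperbolic times, and that recovery holds at every hyperbolic time $i\in[m_0,m)$. We claim that
\begin{equation}\label{Ubound}
U_m\le e^{-\chi(m-m_0)}U_{m_0}+1+C\sum_ie^{-\chi(m-i)/2}\rho(i)^{-1+2\eta},
\end{equation}
where the sum runs over these times $i$. Indeed, $W_l=e^{\chi(l-i)}W_i$ on the gap $[i,i')$. By \eqref{ingap} and $\chi\le c_1/4$, this gap contributes at most $C\rho(i)^{-1-\theta}W_i/W_m$ to $U_m$. Moreover,
\[
W_i/W_m\le e^{-\chi(m-i)/2}e^{-\chi(i'-i)/2}\le e^{-\chi(m-i)/2}\rho(i)^{3\eta},
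\]
by the choice of $\eta$. This proves \eqref{Ubound}.

\subsection{Existence of long runs}

\begin{proposition}\label{start}
Let $n_0\ge2$ and $2\le Y\le r_*^{-1-\eta}$. Along every $\eps$-orbit there is a run $v$, from a time $s\ge n_0$, which has a hyperbolic time $m_0\le n_0+C\log Y$ with
\[
|v_{m_0}|\ge Y,\qquad U_{m_0}\le Cr_*^{-1+2\eta},\qquad|v_l|\ge C^{-1}5^{-(l-s)}\quad\forall l\in[s,m_0].
\]
\end{proposition}

\begin{proof}
Begin with the run from $n_0$ and its hyperbolic time $m=n_0$. As long as $|v_m|<Y$, apply Proposition \ref{gap}. After a recovery, pass to $m'$. After a breakdown, pass to the new run and its hyperbolic time $m''$.

Let $Y_1,Y_2,\dots\in[1,Y)$ be the values of $|v_m|$ at the successive breakdowns. A breakdown with $r_m=r_*$ ends the procedure. Any other breakdown gives $|w_{m''}|\ge2|v_m|^2$. Hence $Y_{i+1}\ge2Y_i^2$. The $i$th run is replaced by one that starts at most $\chi^{-1}\log Y_i+N_1+1$ steps later. So the last run starts before time $n_0+C\log Y$.

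Throughout the procedure $r_m\ge d_0Y^{-2}$, so each step takes time at most $C\log Y$. Also $|v_m|\ge e^{\chi(m-s)}$ at hyperbolic times. Hence the procedure stops at a time $m_0\le n_0+C\log Y$.

The bound on $U_{m_0}$ follows from \eqref{Ubound}, since all depths are at least $r_*$. The lower bound on $|v_l|$ holds up to time $m''$ by Proposition \ref{gap}(ii). In a later gap, \eqref{ingap} gives $|v_l|\ge C^{-1}d_0/|v_m|\ge C^{-1}d_05^{-(l-s)}$.
\end{proof}

A true orbit is an $\eps$-orbit for every $\eps>0$, so along it $Y$ can be arbitrarily large. Thus, for every $z\in R$ and all large $n$,
\begin{equation}\label{window}
\max_{1\le s\le m<n}\|Df^{m-s}(f^s(z))\|\ge e^{n/C}.
\end{equation}

\section{Anti-concentration estimates}\label{sec5}

We now turn to random orbits. Our goal is to bound the probability of a critical time (Proposition \ref{rare}) and the probability that a given vector is strongly contracted for a long time (Proposition \ref{track}).

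\subsection{Spreading at the scale of the noise}
Let $\xi,\xi'$ be independent with law $\nu$. By \ref{H2}, there is $c_0\in(0,1)$ such that every linear form $\ell$ on $\mathbb R^2$ satisfies
\begin{equation}\label{c0}
\PP\big\{|\ell(\xi-\xi')|\ge c_0|\ell(e_1)|\big\}\ge c_0 .
\end{equation}
This is clear if $\nu$ is carried by a horizontal line, since $\nu$ is not a point mass. Otherwise it holds because $\xi-\xi'$ is bounded and has a positive definite covariance matrix.

The next lemma uses the classical reduction to coin tosses; see \cite{AGKW}.

\begin{lemma}\label{lacunary}
Let $\ell_1,\dots,\ell_q$ be linear forms. Suppose that $i_1,\dots,i_n$ are distinct indices with $\|\ell_{i_{j+1}}\|\le\frac{c_0}{10}|\ell_{i_j}(e_1)|$ for $j<n$. Then $\sum_i\ell_i(\xi_i)$ belongs to any given interval of length less than $\frac{c_0}2|\ell_{i_n}(e_1)|$ with probability at most $(1-c_0/2)^n$.
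\end{lemma}

\begin{proof}
Generate each $\xi_{i_j}$ by drawing two independent samples and choosing one with a fair coin. Call $j$ active if the two samples satisfy the inequality in \eqref{c0} for $\ell_{i_j}$. Condition on everything except the coins of the active indices. If two outcomes of these coins first differ at $j$, then the corresponding sums differ by at least
\[
c_0|\ell_{i_j}(e_1)|-2\sum_{j'>j}\|\ell_{i_{j'}}\|\ge\tfrac{c_0}2|\ell_{i_n}(e_1)| .
\]
So at most one outcome gives a sum in the interval. If $M$ is the number of active indices, the probability is at most $\EE2^{-M}\le(1-c_0/2)^n$.
\end{proof}

The following lemma takes the place of a density for the noise.

\begin{lemma}\label{spread}
Let $J\ge1$ and $\eps\le e^{-4\Lambda J}$. For every $z_0\in R$, every linear form $\ell$ of norm one and every $y\in\mathbb R$,
\[
\PP\big\{|\ell(z_J)-y|\le\eps e^{-2\Lambda J}\big\}\le De^{-J/D}.
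\]
\end{lemma}

\begin{proof}
We may assume that $J$ is large. Put $B_n=Df(f^n(z_0))$ and $\ell_i=\ell\circ B_{i,J}$. Since $|z_n-f^n(z_0)|\le5^n\eps$, linearization gives
\[
\Big|\ell(z_J)-\ell(f^J(z_0))-\eps\sum_{i=1}^J\ell_i(\xi_i)\Big|\le25^J\eps^2\le\eps e^{-2\Lambda J}.
\]
So the event confines $\sum_i\ell_i(\xi_i)$ to an interval of length $4e^{-2\Lambda J}$.

By \eqref{window}, there are $1\le s\le m<J$ with $\|B_{s,m}\|\ge e^{J/C}$. Let $H$ be the largest ratio $\|\ell_i\|/\|\ell_j\|$ with $i,j\in[s,m]$. Let $v$ be a tangent orbit over the true orbit, with $\ell(v_J)=0$ and $|v_J|=1$. Then $\ell=\pm\det(v_J,\cdot)$, and hence $\|\ell_i\|=|b|^{J-i}|v_i|$. Inserting this in \eqref{triang} gives $e^{J/C}\le12H^2$.

Thus $\log\|\ell_i\|$, $i\in[s,m]$, covers a range of length at least $J/C$, in steps of size at most $\Lambda$. We can therefore list at least $J/D$ indices $i\in[s,m]$ so that $\|\ell_i\|$ decreases by a factor of at least $20e^\Lambda/c_0$ from each to the next.

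Since $\ell_i(e_2)=\ell_{i+1}(e_1)$, there is $i'\in\{i,i+1\}$ with
\[
|\ell_{i'}(e_1)|\ge\tfrac12\|\ell_i\|\ge\tfrac12e^{-\Lambda J},\qquad\|\ell_{i'}\|\le e^\Lambda\|\ell_i\| .
\]
Lemma \ref{lacunary}, applied to the indices $i'$, completes the proof.
\end{proof}

\subsection{Probability of critical times}
For an integer $k\ge L$ and $r\in[r_*,1]$, let $E(k,r)$ be the event that some tangent orbit $(v_n)_{n\ge k}$ has an $r$-critical hyperbolic time $m$ with
\begin{equation}\label{event}
|v_k|=\min_{k\le n\le m}|v_n|,\qquad\tfrac15\eps r^{-1+2\theta}\le\frac{|v_k|}{|v_m|}\le\eps r^{-1+2\theta},\qquad U_m\le r^{-1+\eta}.
\end{equation}
Here Definition \ref{defhyp} is used with starting time $k$. For fixed $m$ and $t$, these are closed conditions on the noise and on the direction of $v_k$. So $E(k,r)$ is measurable.

\begin{proposition}\label{rare}
There is $\alpha>0$, independent of $\eps,k,r$, such that $\PP(E(k,r))\le Dr^\alpha$.
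\end{proposition}

\begin{proof}
We may assume that $r$ is small, depending on $b$ and $\nu$. Put $J=\lfloor\theta\log(1/r)/(4\Lambda)\rfloor\le k$, and condition on all $\xi_i$ with $i\notin(k-J,k]$. By a \emph{sample} we mean a choice of the remaining $J$ variables for which $E(k,r)$ holds, together with $v,m,t$ as in \eqref{rcrit} and \eqref{event}.

We normalize every sample by $u_t=1$. Then $C^{-1}\le|v_n|\le W_n\le C$ for $m\le n\le t$. Using $\eps\le r^2$, we get
\begin{equation}\label{sizes}
C^{-1}\eps r^{-1+2\theta}\le|v_k|\le C\eps r^{-1+2\theta}\le r,\qquad|v_n|\le W_n\le Ce^{-\chi(t-n)}\quad\forall n\in[k,t].
\end{equation}

\emph{Step 1: linearization.} Fix one sample. By Lemma \ref{onevector}, $\|A_{i,n}\|\le\beta_iW_n$ for $k\le i\le n\le t$, where
\[
\beta_i=C_\theta W_i^\theta\max_{i\le l\le t}|v_l|^{-1-\theta}.
\]
By \eqref{event}, $\beta_k\le C/|v_k|$. Since $W_i\le e^{-\chi(l-i)}W_l$ for $i\le l$,
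\[
S=\sum_{n=k}^{t-1}\beta_{n+1}W_n^2\le C\sum_{l=k}^t\sum_{i=k}^l\frac{W_i^{2+\theta}}{|v_l|^{1+\theta}}\le C(U_m+1)\le Cr^{-1+10\theta}.
\]

Denote any other sample by primes, and put $\Delta_n=z_n'-z_n$. Then $|\Delta_k|\le5^J\eps\le\eps r^{-\theta}$, and the two samples have the same noise after time $k$. So Lemma \ref{perturb} applies on $[k,t]$, with $\delta=0$, $\sigma=Cr^{1-3\theta}$ and $\varkappa\le8\sigma S\le Cr^{7\theta}$. As $16\sigma^2S\le Cr^{1+4\theta}\le r$, it gives
\begin{equation}\label{linear}
|\Delta_n-A_{k,n}\Delta_k|\le rW_n,\qquad\|A'_{k,n}\|\le CW_n/|v_k|\qquad\forall n\in[k,t].
\end{equation}

\emph{Step 2: the possible values of $t$.} By \eqref{sizes}, $t$ is bounded over all samples. Apply Step 1 to a sample with the largest $t$. For any other sample, \eqref{sizes} and \eqref{linear} give
\[
1\le|v'_{t'}|\le\|A'_{k,t'}\||v'_k|\le CW_{t'}\le Ce^{-\chi(t-t')}.
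\]
So $t$ takes at most $C$ values, and we may treat each value separately. From now on we fix one sample and consider only samples with $t'=t$.

\emph{Step 3: a linear constraint.} Let $\ell=e_1^TA_{k,t}$, so that $\ell(v_k)=1$, and put $\gamma=\ell(\Delta_k)$. We claim that
\begin{equation}\label{constraint}
|\gamma|\le Dr^{1-\theta}.
\end{equation}
Let $q\ge1$ be the integer with $|b|^{q+1}<r\le|b|^q$. Since $5^{t-k}\ge1/|v_k|\ge1/r$, we have $t-k\ge2q$.

Put $X_n=A_{k,n}(\Delta_k-\gamma v_k)$. The vector $X_t$ is vertical, so
\[
|X_t|=|\det(v_t,X_t)|=|b|^{t-k}|\det(v_k,\Delta_k)|\le|b|^{2q}r .
\]
Iterating backwards, we get $|X_n|\le r$ for $t-q\le n\le t$. By \eqref{linear}, $|\Delta_n-\gamma v_n|\le Cr$ for these $n$. Hence, for $0\le j\le q$,
\[
|x'_t-x_t|\ge|\gamma|-Cr,\qquad|\Delta_{t\pm j}|\le C5^j(|\gamma|+r).
\]
By \eqref{sizes} and \eqref{rcrit}, both samples satisfy $|v_{t-j}|\le C$ and $|v_{t+j}|\le2C_1^{j+1}|b|^j$ for $0\le j\le q$.

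Now apply \eqref{wronsk} between the times $t-q$ and $t+q$, and multiply by $(-b)^t/(2a)$. The term $l=t$ equals $x'_t-x_t$. The other terms of the sum add up to at most
\[
C(|\gamma|+r)\sum_{j\ge1}(5C_1^2|b|)^j\le\tfrac12(|\gamma|+r).
\]
The right-hand side is at most $C(C_1^2|b|)^q\le C|b|^{(1-\theta)q}\le Dr^{1-\theta}$. This proves \eqref{constraint}.

\emph{Step 4: conclusion.} We have $\|\ell\|\ge1/|v_k|$. By \eqref{sizes} and \eqref{constraint}, every sample with $t'=t$ satisfies
\[
\frac{|\ell(z'_k)-\ell(z_k)|}{\|\ell\|}\le D\eps r^\theta\le\eps r^{\theta/2}\le\eps e^{-2\Lambda J}.
\]
Here $\ell$ and $z_k$ belong to the fixed sample, and $z_{k-J}$ is determined by the conditioning. Also $\eps\le r^\theta\le e^{-4\Lambda J}$. By Lemma \ref{spread}, the conditional probability of the last display is at most $De^{-J/D}\le Dr^\alpha$.
\end{proof}

\subsection{Probability of prolonged contraction}

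\begin{proposition}\label{track}
Let $q=\lceil L\rceil$. For every $z_0\in R$ and every unit vector $V$,
\[
\PP\big\{|A_{0,l}V|\le|b|^{0.9l}\ \ \forall l\le q\big\}\le D\eps^{1/D}.
\]
\end{proposition}

\begin{proof}
Fix one realization in this event and write $v_l=A_{0,l}V$. Denote any other realization in the event by primes. For $l\le q$ we have $|z'_l-z_l|\le5^l\eps$ and
\[
\Big|z'_l-z_l-\eps\sum_{i=1}^lA_{i,l}(\xi'_i-\xi_i)\Big|\le25^l\eps^2 .
\]
Moreover,
\[
|u'_l-u_l|\le\min\{25^l\eps,\,2|b|^{0.9l}\}\le2\cdot5^l\eps^{1/2}|b|^{0.45l}.
\]
Apply \eqref{wronsk} between the times $0$ and $q$. Its right-hand side is at most $|b|^{0.8q}\le\eps^2$. On the left, replace $u'_l$ by $u_l$, and then $x'_l-x_l$ by its linear approximation. The errors form geometric series of total size at most $C\eps^{3/2}$. Therefore
\begin{equation}\label{trackconstraint}
\Big|\sum_{i=1}^{q-1}\ell_i(\xi'_i-\xi_i)\Big|\le C\eps^{1/2},\qquad\text{where }\ell_i=\sum_{l=i}^{q-1}(-b)^{-l}u_l^2\,e_1^TA_{i,l}.
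\end{equation}
These forms depend only on the fixed realization. It remains to find indices to which Lemma \ref{lacunary} applies.

Put $\phi_l=\log|v_l|-0.8\,l\log|b|$. Then $\phi_0=0$, $\phi_{l+1}\ge\phi_l-\Lambda$, and $\phi_l\le-l$ for $l\le q$. For $1\le i\le L/(8\Lambda^2)$, let $j_i$ be the last $l\le q$ with $\phi_l\ge-i\Lambda$. These times are strictly increasing and lie in $[1,L/(8\Lambda)]$. Each $j=j_i$ satisfies
\[
|v_l|\le|b|^{0.8(l-j)}|v_j|\qquad\forall l\in[j,q].
\]
The second coordinate of $v_j$ is $u_{j+1}+2ax_ju_j$. So $|v_j|\le5|u_j|+|v_{j+1}|$, which gives $|u_j|\ge|v_j|/6$. Thus the term $l=j$ dominates in $\ell_j$. With $M_j=|b|^{-j}|v_j|^2$, we obtain
\[
M_j/60\le|\ell_j(e_1)|\le\|\ell_j\|\le2M_j .
\]
Finally, $M_{j_{i+1}}\le|b|^{0.6}M_{j_i}$ and $M_{j_i}\ge e^{-2\Lambda j_i}\ge\eps^{1/4}$. Keep the times $j_i$ for which $i$ is a multiple of a sufficiently large integer, depending on $c_0$. There are at least $L/D$ of them, and Lemma \ref{lacunary} bounds the probability of \eqref{trackconstraint} by $(1-c_0/2)^{L/D}$.
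\end{proof}

\section{Positivity of the Lyapunov exponent}\label{sec6}

Here we combine the two previous sections. The first estimate below gives Theorem \ref{thmA}, and the second will give the convergence of the exponents.

\begin{proposition}\label{main}
Let $n=\lceil L^2\rceil$. As $\eps\to0$, uniformly in $z_0\in R$ and in the unit vector $V$,
\begin{equation}\label{main1}
\frac1n\EE\log|A_{0,n}V|\ge\chi-o(1).
\end{equation}
Moreover, there is a sequence $\delta_T\to0$ such that, for each fixed large $T$,
\begin{equation}\label{main2}
\frac1n\EE\log|A_{0,n}V|\ge\frac1{nT}\sum_{i<n}\EE\log\|A_{i,i+T}\|-\delta_T-o(1).
\end{equation}
\end{proposition}

\begin{proof}
Write $V_l=A_{0,l}V$ and $q=\lceil L\rceil$. Let $G$ be the event that
\begin{itemize}
\item $E(k,r_*)$ fails for all $k\in[L,n]$, and
\item there is no $s\le n$ such that $|V_{s+j}|\le|b|^{0.9j}|V_s|$ for all $j\le q$.
\end{itemize}
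By Propositions \ref{rare} and \ref{track} and the Markov property, $\PP(G)=1-o(1)$. After normalization, the random variables in \eqref{main1} and \eqref{main2} are bounded by $\Lambda$. So the complement of $G$ contributes $o(1)$.

Fix a realization in $G$. Let $v,s,m_0$ be given by Proposition \ref{start} with $n_0=q$ and $Y=r_*^{-1-\eta}$. Then $L\le s\le m_0\le CL$. We will use the following observation twice.
\begin{itemize}
\item[$(*)$] Let $r\in[r_*,1]$. Let $m\le n$ be an $r$-critical hyperbolic time of $v$, with $U_m\le r^{-1+\eta}$ and $\eps r^{-1+2\theta}|v_m|\ge1$. Let $k$ be the last time in $[s,m]$ with $|v_k|\le\eps r^{-1+2\theta}|v_m|$. Then \eqref{event} holds, and so does $E(k,r)$.
\end{itemize}
Indeed, $k$ exists because $|v_s|=1$. Also $k<m$ and $|v_k|\ge|v_{k+1}|/5$. Moving the starting time from $s$ to $k$ keeps $m$ hyperbolic and does not increase $U_m$.

\emph{Step 1: the run recovers up to time $n$.} At hyperbolic times $m\ge m_0$ we have $|v_m|\ge Y$, and hence $r_m=r_*$. Suppose that $m\in[m_0,n]$ is the first one at which recovery fails. Then $m$ is $r_*$-critical, and \eqref{Ubound} gives $U_m\le Cr_*^{-1+2\eta}\le r_*^{-1+\eta}$. Since $\eps r_*^{-1+2\theta}Y=r_*^{-7\theta}\ge1$, observation $(*)$ contradicts the definition of $G$.

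So $[m_0,n]$ is covered by gaps of depth at least $r_*$. If $l$ lies in a gap of depth $\rho$, then \eqref{ingap} gives
\begin{equation}\label{lower}
|v_l|\ge C^{-1}\rho W_l\ge C^{-1}r_*Ye^{\chi(l-m_0)}\ge e^{\chi(l-m_0)}.
\end{equation}

\emph{Step 2: the vector $V$ follows the run.} We now know that $|v_l|\ge C^{-1}5^{-(l-s)}$ for all $l\in[s,n]$. Write $V_l/|V_s|=\gamma_lv_l+V_l^\perp$. By \eqref{split},
\[
|V_l^\perp|\le C(5|b|)^{l-s},\qquad|\gamma_{l+1}-\gamma_l|\le C(25|b|)^{l-s}.
\]
If $|\gamma_n|\le|b|^q$, then $|\gamma_{s+j}|\le C(25|b|)^j$ for $j\le q$. This gives
\[
|V_{s+j}|/|V_s|\le C(125|b|)^j\le|b|^{0.9j}\qquad\forall j\in[1,q],
\]
which is impossible on $G$. Hence $|V_n|\ge|b|^q|v_n||V_s|$. Since $|V_s|\ge e^{-\Lambda s}$,
\begin{equation}\label{follow}
\log|V_n|\ge\log|v_n|-DL .
\end{equation}
Together with \eqref{lower}, this proves \eqref{main1}.

\emph{Step 3: deep gaps are rare.} Let $\varrho>0$ be small and independent of $\eps$. Call a time $l\in[m_0,n]$ \emph{deep} if it lies in a gap $[m,m')$ with $\rho(m)\le\varrho$. For such a gap, let $\bar m\in[m_0,m]$ be a hyperbolic time that maximizes $e^{\chi\bar m/4}/\rho(\bar m)$. Then $\rho(\bar m)\le e^{-\chi(m-\bar m)/4}\rho(m)$. Therefore
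\[
\rho(\bar m)\le\varrho,\qquad[m,m')\subset\big[\bar m,\ \bar m+C\log(1/\rho(\bar m))\big].
\]
The times $\bar m\le m_0+L/\chi$ thus account for at most $CL$ deep times.

Suppose that $\bar m>m_0+L/\chi$. Then $|v_{\bar m}|\ge1/\eps$ and $e^{-\chi(\bar m-m_0)}U_{m_0}\le1$. By maximality, $\rho(i)^{-1}\le e^{\chi(\bar m-i)/4}\rho(\bar m)^{-1}$ for the hyperbolic times $i\in[m_0,\bar m)$. So \eqref{Ubound} gives $U_{\bar m}\le C\rho(\bar m)^{-1+2\eta}$.

Let $r$ be the power of $2$ in $[\rho(\bar m),2\rho(\bar m))$. If $\varrho$ is small enough, $(*)$ applies to $\bar m$ and $r$, and gives $k\in[L,n]$ for which $E(k,r)$ holds. The pair $(k,r)$ determines $|v_{\bar m}|$ up to a factor of $5$. The norm grows by a factor of at least $e^\chi$ between hyperbolic times, so each pair arises from at most $C$ times $\bar m$. The number of deep times is therefore at most
\[
Z=CL+C\sum_r\log(1/r)\sum_{L\le k\le n}\mathbf 1_{E(k,r)},
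\]
where $r$ runs over the powers of $2$ in $[r_*,2\varrho]$. By Proposition \ref{rare},
\begin{equation}\label{EZ}
\EE Z\le CL+Dn\varrho^{\alpha/2}.
\end{equation}

\emph{Step 4: comparison with norms.} For $m_0\le i\le n-T$, consider
\[
\log\|A_{i,i+T}\|-\log\big(|v_{i+T}|/|v_i|\big).
\]
This quantity is always at most $2\Lambda T$. If $[i,i+T]$ contains no deep time, then \eqref{lower} gives $|v_l|\ge C^{-1}\varrho|v_i|$ on this interval. In that case Lemma \ref{onevector}, with $\vartheta=1$, bounds the quantity by $C\log(1/\varrho)$. At most $(T+1)Z$ of the intervals contain a deep time, and at most $m_0+T$ indices $i<n$ have been left out. Summing over $i$ and telescoping, we obtain
\[
\sum_{i<n}\log\|A_{i,i+T}\|\le T\log|v_n|+Cn\log(1/\varrho)+DT^2Z .
\]
Take $\varrho=e^{-\sqrt T}$, divide by $nT$, and use \eqref{follow} and \eqref{EZ}. This gives \eqref{main2} with $\delta_T=CT^{-1/2}+DTe^{-\alpha\sqrt T/2}$.
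\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Estimate \eqref{main1} gives \eqref{EoA} with $\chi_0=\chi/2$. By the Markov property, the increments of $\log|A_{0,l}V|$ over consecutive blocks of length $n$ have conditional expectation at least $\chi_0n$. They are bounded, so \eqref{as} follows from the strong law of large numbers for martingale differences.
\end{proof}

\section{SRB measures and the zero-noise limit}\label{sec7}

To prove Theorem \ref{thmB}, we follow the strategy of Cowieson and Young \cite{CY}, which is to pass to the limit in the entropy formula. It needs that formula for the random system, and convergence of the exponents. Both will come from Section \ref{sec6}.

Extend $f$ from a large disc to a $C^\infty$ diffeomorphism of the sphere. Extend the translation by $\eps\xi$ as the time-one map of the vector field $\eps\xi$ multiplied by a fixed cut-off function. This does not change the dynamics on $R$. The resulting random diffeomorphisms converge to the extension of $f$ in every $C^r$ norm as $\eps\to0$, uniformly in $\xi$. We can therefore use the following two results.
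\begin{itemize}
\item \emph{Measure rigidity} \cite[Theorem 3.1]{BRH}. Consider independent, identically distributed diffeomorphisms of a closed surface, bounded in $C^2$ together with their inverses. Let $\mu$ be an ergodic stationary measure with no zero exponent. Then $\mu$ is finitely supported, or $\mu$ is SRB, or the stable subspace at $\mu$-almost every point is almost surely independent of the noise.
\item \emph{Upper semicontinuity of entropy} \cite{CY}. Suppose that random diffeomorphisms of a closed manifold converge uniformly in $C^\infty$ to a diffeomorphism, and that stationary measures $\mu_j$ converge weakly to $\mu$. Then $\limsup h(\mu_j)\le h(\mu)$. This comes from Yomdin's estimates, which hold for every sequence of maps in a $C^\infty$-bounded family and involve no density.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thmB}]
(i) Let $\mu$ be an ergodic stationary measure on $R$. By \eqref{as}, $\lambda(\mu)\ge\chi_0$, so $\mu$ has one exponent of each sign. Again by \eqref{as}, no given vector at a given point is contracted with positive probability. So the stable direction depends on the noise.

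Suppose that the support $F$ of $\mu$ is finite. Then $f(F)+\eps\xi=F$ for $\nu$-almost every $\xi$. Taking barycentres shows that $\nu$ is a point mass, contrary to \ref{H2}. By measure rigidity, $\mu$ is SRB.

(ii) Let $\mu_j\to\mu$ be stationary measures at levels $\eps_j\to0$, not necessarily ergodic for the moment. Then $\mu$ is $f$-invariant, and $\lambda_T(\mu_j)\to\lambda_T(\mu)$ for each $T$.

Consider the Markov chain $(z_l,V_l/|V_l|)$ on $R\times S^1$. Let $\hat\mu_j$ be any stationary measure of this chain that projects to $\mu_j$. One exists by the Krylov--Bogolyubov argument. Put
\[
\hat\lambda_j=\int\log|Df(z)V|\,d\hat\mu_j(z,V).
\]
By stationarity, $\hat\lambda_j=\frac1n\int\EE\log|A_{0,n}V|\,d\hat\mu_j$ for every $n$. Integrating \eqref{main2}, we obtain
\[
\lambda_T(\mu_j)-\delta_T-o(1)\le\hat\lambda_j\le\lambda(\mu_j)\le\lambda_T(\mu_j).
\]
Letting $j\to\infty$ and then $T\to\infty$ gives
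\begin{equation}\label{limit}
\lim_j\hat\lambda_j=\lim_j\lambda(\mu_j)=\lambda(\mu).
\end{equation}

Next, every ergodic $f$-invariant measure $\mu'$ on $R$ has a positive exponent. To see this, fix $T$ and a $\mu'$-typical point $z$. Subadditivity and the ergodic theorem for $\log\|Df^T\|$ give
\[
\log\|Df^{m-s}(f^s(z))\|\le(m-s)\lambda_T(\mu')+o(n),
\]
uniformly in $s\le m<n$. By \eqref{window}, $\lambda_T(\mu')\ge1/C$. This holds for all $T$, so $\lambda(\mu')\ge1/C$.

Now assume that the $\mu_j$ are ergodic. By (i), \eqref{limit} and upper semicontinuity of entropy,
\[
h(\mu)\ge\limsup_jh(\mu_j)=\lim_j\lambda(\mu_j)=\lambda(\mu).
\]
There is exactly one positive exponent at $\mu$-almost every point, so Ruelle's inequality gives $h(\mu)\le\lambda(\mu)$. Thus $\mu$ satisfies the entropy formula. By the theorem of Ledrappier and Young \cite{LY85}, it has absolutely continuous conditional measures on unstable manifolds.

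(iii) By (ii) and compactness, the ergodic stationary measures converge to $\mu_0$ uniformly as $\eps\to0$. By ergodic decomposition, so do all stationary measures. Together with \eqref{limit}, this shows that for small $\eps$ every stationary measure $\hat\mu$ on $R\times S^1$ satisfies
\[
\Big|\int\varphi\,d\hat\mu-\int\varphi\,d\mu_0\Big|+\Big|\int\log|Df(z)V|\,d\hat\mu-\lambda(\mu_0)\Big|\le\delta .
\]
For a Feller chain on a compact space, started at any point, almost surely every limit point of the empirical measures is stationary \cite{Breiman}. Applying this to the chain on $R\times S^1$ proves (iii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGKW} M. Aizenman, F. Germinet, A. Klein and S. Warzel. On Bernoulli decompositions for random variables, concentration bounds, and spectral localization. \emph{Probab. Theory Related Fields} 143 (2009).

\bibitem{Alves} J. F. Alves. SRB measures for non-hyperbolic systems with multidimensional expansion. \emph{Ann. Sci. \'Ecole Norm. Sup.} 33 (2000).

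\bibitem{BaV} V. Baladi and M. Viana. Strong stochastic stability and rate of mixing for unimodal maps. \emph{Ann. Sci. \'Ecole Norm. Sup.} 29 (1996).

\bibitem{BC} M. Benedicks and L. Carleson. The dynamics of the H\'enon map. \emph{Ann. of Math.} 133 (1991).

\bibitem{BV} M. Benedicks and M. Viana. Random perturbations and statistical properties of H\'enon-like maps. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 23 (2006), 713--752.

\bibitem{BY92} M. Benedicks and L.-S. Young. Absolutely continuous invariant measures and random perturbations for certain one-dimensional maps. \emph{Ergodic Theory Dynam. Systems} 12 (1992).

\bibitem{BY93} M. Benedicks and L.-S. Young. Sinai--Bowen--Ruelle measures for certain H\'enon maps. \emph{Invent. Math.} 112 (1993).

\bibitem{BXY1} A. Blumenthal, J. Xue and L.-S. Young. Lyapunov exponents for random perturbations of some area-preserving maps including the standard map. \emph{Ann. of Math.} 185 (2017).

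\bibitem{BXY2} A. Blumenthal, J. Xue and L.-S. Young. Lyapunov exponents and correlation decay for random perturbations of some prototypical 2D maps. \emph{Comm. Math. Phys.} 359 (2018).

\bibitem{BS} J. P. Boro\'nski and S. \v Stimac. The pruning front conjecture, folding patterns and classification of H\'enon maps in the presence of strange attractors. arXiv:2302.12568.

\bibitem{Breiman} L. Breiman. The strong law of large numbers for a class of Markov chains. \emph{Ann. Math. Statist.} 31 (1960).

\bibitem{BRH} A. Brown and F. Rodriguez Hertz. Measure rigidity for random dynamics on surfaces and related skew products. \emph{J. Amer. Math. Soc.} 30 (2017).

\bibitem{Chung} P. N. Chung. Stationary measures and orbit closures of uniformly expanding random dynamical systems on surfaces. arXiv:2006.03166.

\bibitem{CY} W. Cowieson and L.-S. Young. SRB measures as zero-noise limits. \emph{Ergodic Theory Dynam. Systems} 25 (2005).

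\bibitem{DFO} D. Dolgopyat, B. Fayad and A. Okunev. Long-time stochasticity for periodic iterations of random surface maps. arXiv:2610.42083.

\bibitem{LY85} F. Ledrappier and L.-S. Young. The metric entropy of diffeomorphisms. I. \emph{Ann. of Math.} 122 (1985).

\bibitem{LY91} F. Ledrappier and L.-S. Young. Stability of Lyapunov exponents. \emph{Ergodic Theory Dynam. Systems} 11 (1991).

\bibitem{LS} Z. Lian and M. Stenlund. Positive Lyapunov exponent by a random perturbation. \emph{Dyn. Syst.} 27 (2012).

\bibitem{LQ} P.-D. Liu and M. Qian. \emph{Smooth Ergodic Theory of Random Dynamical Systems}. Lecture Notes in Math. 1606, Springer, 1995.

\bibitem{Now} T. Nowicki. Some dynamical properties of S-unimodal maps. \emph{Fund. Math.} 142 (1993).

\bibitem{Shen} W. Shen. On stochastic stability of non-uniformly expanding interval maps. \emph{Proc. Lond. Math. Soc.} 107 (2013).

\bibitem{WY} Q. Wang and L.-S. Young. Strange attractors with one direction of instability. \emph{Comm. Math. Phys.} 218 (2001), 1--97.

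\bibitem{Y86} L.-S. Young. Stochastic stability of hyperbolic attractors. \emph{Ergodic Theory Dynam. Systems} 6 (1986).

\end{thebibliography}
\end{document}
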